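\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\dist}{{\rm dist}}
\newcommand{\Levi}{{\rm Levi}}
\newcommand{\bZ}{{\mathbf Z}}
\newcommand{\bz}{{\mathbf z}}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\bf Maximum Principle and Kohn Algorithm}
\centerline{\bf for Systems of Complex Vector Fields}

\bigbreak
This note has three goals. (i) To prove that a smooth locally integrable system of complex vector fields, of any rank and corank, is locally solvable in top degree if and only if its solutions obey the maximum principle (Theorem (2.1)). (ii) To construct a Kohn algorithm for such systems, with no assumption of pseudoconvexity, and to prove that when it terminates the same maximum principle is necessary and sufficient for hypoellipticity (Theorem (3.4)). (iii) To find, for real-analytic systems, the exact geometric condition for termination (Theorem (3.5)). The obstructions turn out to be pseudoconcave submanifolds of the characteristic set, and they need not contain complex curves.

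\medbreak In [Siu2017, \S5] Siu carried the multipliers of [Kohn1979] from the complex Neumann problem over to general systems. In (5.4) of that paper he asked for a geometric condition, comparable to finite type, which would solve the regularity problem. We take up this question for locally integrable systems with one unknown function. For real vector fields the answer is the bracket condition of [H\"ormander1967]. For complex vector fields the bracket condition no longer gives a gain of derivatives [Kohn2005], and there are real-analytic involutive systems which are hypoelliptic but satisfy no subelliptic estimate in $L^2$ [Journ\'e-Tr\'epreau2006].

\medbreak We therefore replace integration by parts with the maximum principle. A multiplier will be a function on phase space which is forced to be small wherever an approximate solution is close to its maximum. The basic observation is that an approximate solution, restricted to a thin neighborhood of a connected piece of a level set of the first integrals, can be replaced by an exact solution at the cost of a power of the frequency.

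\medbreak After the background in \S1 we treat solvability in \S2. The algorithm and the two theorems about it are stated in \S3 and proved in \S4--\S6. The last section contains the application to CR manifolds, examples, and the limits of the results.

\medbreak We write $z\cdot w=\sum z_kw_k$ and $z^2=z\cdot z$. The open ball of radius $R$ about $0$ is $B_R$. The letters $C,c$ denote positive constants which may change from line to line. A quantity is {\it negligible}, or $O(\lambda^{-\infty})$, if it is $O(\lambda^{-N})$ for every $N$ as $\lambda\to\infty$. A {\it quadratic polynomial} is a holomorphic polynomial of degree at most $2$.

\vskip.3in\noindent{\sc Table of Contents}

\medbreak\noindent\S 1. Background and Motivation for Maximum Principle

\smallbreak\noindent\S 2. Local Solvability in Top Degree

\smallbreak\noindent\S 3. Generation of Multipliers on Characteristic Set

\smallbreak\noindent\S 4. Maximum Principle in Phase Space

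\smallbreak\noindent\S 5. Hypoellipticity from Termination of Algorithm

\smallbreak\noindent\S 6. Geometric Condition for Termination in Real-Analytic Case

\smallbreak\noindent\S 7. Application to CR Manifolds and Examples

\vskip.4in\noindent{\bf\S 1.} {\sc Background and Motivation for Maximum Principle}

\bigbreak\noindent(1.1) {\it Locally Integrable Systems.} Let $L_1,\cdots,L_n$ be smooth complex vector fields, linearly independent at every point of an open neighborhood $M$ of $0$ in $\R^{m+n}$, with $m,n\geq1$. We always assume that the system is {\it locally integrable}. This means that there is a smooth map $Z:M\to\C^m$ with
$$dZ_1\wedge\cdots\wedge dZ_m\neq0,\qquad L_jZ_k=0 .$$
The numbers $n$ and $m$ are the {\it rank} and the {\it corank}. A function $h$ with $L_jh=0$ for all $j$ is a {\it solution}. Examples are the tangential Cauchy-Riemann equations of embedded CR manifolds and all real-analytic involutive systems. For the general theory see [Berhanu-Cordaro-Hounie2008].

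\medbreak After an affine change of $Z$ there are coordinates $(x,t)\in\R^m\times\R^n$, centered at any given point, in which
$$Z=x+i\phi(x,t),\qquad \phi(0)=0,\qquad \phi_x(0)=0,\leqno{(1.1.1)}$$
with $\phi$ real. In these coordinates we use the basis of the system for which $L_jt_k=\delta_{jk}$. By Stokes' theorem the transpose of $L_j$ with respect to the complex density $dZ\,dt=\det Z_x\,dx\,dt$ is then $-L_j$.

\bigbreak\noindent(1.2) {\it Two Problems.} The system is {\it hypoelliptic} in $U$ if a distribution $u$ on an open subset of $U$ is smooth whenever all $L_ju$ are smooth. The {\it equation of top degree} is
$$\sum_{j=1}^n{}^tL_j\,u_j=f,\leqno{(1.2.1)}$$
where ${}^tL_j$ is the transpose. Neither hypoellipticity nor the solvability of (1.2.1) depends on the choice of basis or of density. Neither is affected by adding Lie brackets to a family of vector fields. Our results therefore apply to any family of real-analytic complex vector fields, near any point where the Lie algebra it generates has constant rank.

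\medbreak For one vector field the two problems were solved in [Nirenberg-Treves1963] and [Treves1971]. For systems, Cordaro and Hounie showed that a solution with a peak obstructs the solvability of (1.2.1), and they proved the converse in corank one [Cordaro-Hounie1990, Cordaro-Hounie1999]. On a CR manifold the obstruction is a definite Levi form [Andreotti-Fredricks-Nacinovich1981]. We know of no earlier proof of the converse in arbitrary corank.

\medbreak Hypoellipticity has been obtained from $L^2$ estimates under various concavity conditions [Hill-Nacinovich2000, Altomani-Hill-Nacinovich-Porten2010], and maximal hypoellipticity is studied microlocally in [Mohsen2026]. Closest in spirit to our method is [Maire1980], where supremum norms are used for tube systems, that is, systems with $\phi$ independent of $x$.

\bigbreak\noindent(1.3) {\it Property (MP).} A real function $\psi$ {\it obeys the maximum principle} in $U$ if $\max_{\bar V}\psi=\max_{\partial V}\psi$ for every nonempty open $V\Subset U$ on whose closure $\psi$ is defined and continuous. The system has {\it property (MP)} in $U$ if $\re q(Z)$ obeys the maximum principle in $U$ for every quadratic polynomial $q$.

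\bigbreak\noindent(1.4) {\it Lemma.} Let $\psi$ be smooth and plurisubharmonic on $\C^m$, and suppose that $\psi(Z)$ violates the maximum principle in $U$. Then there are an open set $V'\Subset U$, a point $p_1\in V'$, a number $c>0$ and a quadratic polynomial $q$ with $q(Z(p_1))=0$ such that
$$\re q(Z)\leq-c|Z-Z(p_1)|^2\ \ {\rm on}\ \bar V',\qquad \re q(Z)<0\ \ {\rm on}\ \partial V'.$$
In particular (MP) implies the maximum principle for every such $\psi(Z)$.

\medbreak\noindent{\it Proof.} Let $V$ be a set on which the principle fails. Adding a small multiple of $|z|^2$, we may assume that $\psi$ is strictly plurisubharmonic. Let $p_1\in V$ be a maximum point and $z_1=Z(p_1)$. Taylor's formula gives $q$ with $q(z_1)=0$ and $\psi(z)\geq\psi(z_1)+\re q(z)+c|z-z_1|^2$ for $|z-z_1|\leq\rho$. Take $V'=V\cap\{|Z-z_1|<\rho\}$. Q.E.D.

\bigbreak\noindent(1.5) {\it Chains of Cubes.} Let $\omega$ be a connected subset of a fixed ball in $\R^e$ and let $0<\rho\leq1$. Any two points of $\bar\omega$ can be joined, within distance $\rho$ of $\omega$, by a polygon of length at most $C\rho^{1-e}$. Indeed, in a grid of closed cubes of diameter $\rho/2$, those which meet $\bar\omega$ have a connected union and number $O(\rho^{-e})$. One passes through a chain of them without repetition. No regularity of $\omega$ is needed.

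\vskip.3in\noindent{\bf\S 2.} {\sc Local Solvability in Top Degree}

\bigbreak\noindent(2.1) {\it Theorem (Solvability and Maximum Principle).} For a smooth locally integrable system the following are equivalent.
\begin{itemize}
\item[(a)] In some neighborhood of $0$ the real part of every smooth local solution obeys the maximum principle.
\item[(b)] The system has property (MP) in some neighborhood of $0$.
\item[(c)] There is a neighborhood $U$ of $0$ such that (1.2.1) has a solution $u_1,\cdots,u_n\in C^\infty(U)$ for every $f\in C^\infty(M)$.
\item[(d)] For every $f\in C^\infty(M)$ the equation (1.2.1) has a distribution solution in some neighborhood of $0$.
\end{itemize}

\noindent Clearly (a) implies (b), and (c) implies (d). The other two implications are proved in (2.4) and (2.5).

\bigbreak\noindent(2.2) {\it Smoothing Operator Commuting with the System.} We use the Gaussian approximation of [Baouendi-Treves1981] in all $d=m+n$ variables. Dilating the coordinates $t$ in (1.1.1) makes $d\phi(0)$ as small as we like. After cutting off $\phi$ away from $0$ we may assume that it has compact support in $\R^d$ and that $|d\phi|\leq\frac12$. Put $p=(x,t)$ and $\bZ(p)=(Z(p),t)\in\C^d$. Then
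$$\re(\bZ(p)-\bZ(p'))^2\geq\tfrac34|p-p'|^2.$$
Let $T_1,\cdots,T_d$ be the vector fields dual to $d\bZ_1,\cdots,d\bZ_d$. Then $T_{m+j}=L_j$, and ${}^tT_k=-T_k$ with respect to $d\bZ=dZ\,dt$. For a distribution $v$ with compact support define the entire function
$$E_sv(\bz)=(4\pi s)^{-d/2}\int e^{-(\bz-\bZ)^2/4s}\,v\,d\bZ\qquad(0<s\leq1),$$
and put $v_s=E_sv\circ\bZ$ and $P=\sum T_k^2$. Integration by parts gives
$$\frac{\partial}{\partial\bz_k}E_sv=E_sT_kv,\qquad\frac{\partial v_s}{\partial s}=Pv_s .$$
By the approximation formula of Baouendi and Treves, $v_s\to v$ as distributions when $s\to0$.

\medbreak Let $\|v\|_{-k}\in[0,\infty]$ be the supremum of $|\int v\varphi\,d\bZ|$ over test functions with $\|\varphi\|_{C^k}\leq1$, and put $\|Lv\|_{-k}=\sum_j\|L_jv\|_{-k}$. If $|\bz-\bZ(p)|\leq C\sqrt s$, the derivatives of order at most $k$ of the kernel at $p'$ are bounded by $C_ks^{-(d+k)/2}e^{-|p-p'|^2/16s}$. For such $\bz$, and for $v$ supported in $\bar B_R$, it follows that
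$$|E_sv(\bz)|\leq C_ks^{-(d+k)/2}\|v\|_{-k},\leqno{(2.2.1)}$$
$$|E_sv(\bz)|\leq C_le^{-c/s}\|v\|_{-l}\quad{\rm if}\ |p|\geq2R.\leqno{(2.2.2)}$$

\bigbreak\noindent(2.3) {\it Lemma.} Suppose that (MP) holds in $B_{3R}$. For all $k,l$, all $0<s\leq1$ and all distributions $v$ supported in $\bar B_R$,
$$\max_{\bar B_{3R}}|v_s|\leq C_ks^{-(2d+k+1)/2}\|Lv\|_{-k}+C_le^{-c/s}\|v\|_{-l}.$$

\medbreak\noindent{\it Proof.} Put $\rho=\sqrt s$ and $\eta=\rho^{1-d}s^{-(d+k)/2}\|Lv\|_{-k}$. Let $\mu$ be the maximum of $|v_s|e^{|Z|^2}$ on $\bar B_{3R}$, attained at $p_0=(x_0,t_0)$, and put $z_0=Z(p_0)$. By (2.2.2) we may assume that $|p_0|<2R$. Let $\omega$ be the component of $\{p\in B_{3R}:|Z(p)-z_0|<\rho\}$ which contains $p_0$. We claim that
$$|E_sv(z,t)-E_sv(z,t_0)|\leq C\eta\quad{\rm for}\ (x,t)\in\bar\omega,\ |z-z_0|\leq\rho.\leqno{(2.3.1)}$$
To see this, join $p_0$ to $(x,t)$ by a polygon as in (1.5). At each of its points $p'=(x',t')$ we have $|(z,t')-\bZ(p')|\leq C\rho$. Hence (2.2.1) applies to $\partial_{t_j}E_sv=E_sL_jv$ at $(z,t')$. Integration along the projection of the polygon to $t$-space, with $z$ fixed, gives (2.3.1).

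\medbreak If $\bar\omega$ contains a point $(x,t)$ outside $B_{2R}$, then (2.3.1) with $z=z_0$ and (2.2.2) give $|v_s(p_0)|\leq C\eta+C_le^{-c/s}\|v\|_{-l}$, which suffices.

\medbreak Otherwise $\omega\Subset B_{2R}$, and $|Z-z_0|=\rho$ on $\partial\omega$. The entire function
$$H(z)=E_sv(z,t_0)\exp(2\bar z_0\cdot z-|z_0|^2)$$
has modulus $|E_sv(z,t_0)|\exp(|z|^2-|z-z_0|^2)$. So $|H(Z(p_0))|=\mu$, while (2.3.1) gives $|H(Z)|\leq(\mu+C\eta)e^{-\rho^2}$ on $\partial\omega$. By Lemma (1.4) the function $|H(Z)|^2$ obeys the maximum principle. Hence $\mu\leq C\eta/\rho^2$. Q.E.D.

\bigbreak\noindent(2.4) {\it Proof That (b) Implies (c).} Fix $k$ and an integer $\nu>(2d+k+1)/2$. Let $v$ be supported in $\bar B_R$ with $\|Lv\|_{-k}<\infty$. By Taylor's formula in $s$, for $0<\sigma\leq1$ we have on $B_{3R}$
$$v=\sum_{j<\nu}\frac{(-\sigma)^j}{j!}P^jv_\sigma+\frac{(-1)^\nu}{(\nu-1)!}P^\nu\int_0^\sigma s^{\nu-1}v_s\,ds.$$
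The integral converges uniformly by Lemma (2.3). Testing against functions cut off near $\bar B_R$, we get
$$\|v\|_{-2\nu}\leq C_{k,\sigma}\|Lv\|_{-k}+C_{k,l}\,e^{-c/\sigma}\|v\|_{-l},$$
with $C_{k,l}$ independent of $\sigma$. Taking $l$ to be the order of $v$ shows that the left side is finite. Now take $l=2\nu$ and $\sigma$ so small that the last term can be absorbed. This gives
$$\|v\|_{-2\nu}\leq C_k\|Lv\|_{-k}\quad{\rm for\ all}\ v\ {\rm supported\ in}\ \bar B_R.\leqno{(2.4.1)}$$
A continuous linear map between Fr\'echet spaces is surjective if and only if, under its transpose, the inverse image of every bounded set is bounded [Meise-Vogt1997, Theorem 26.1]. The dual of $C^\infty(\bar B_R)$ consists of the distributions supported in $\bar B_R$, and a set of these is bounded precisely when it is bounded in some norm $\|\cdot\|_{-k}$. By (2.4.1) the map $(u_j)\mapsto\sum{}^tL_ju_j$ from $C^\infty(\bar B_R)^n$ to $C^\infty(\bar B_R)$ is surjective. Q.E.D.

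\bigbreak\noindent(2.5) {\it Proof That (d) Implies (a).} This is the classical argument of H\"ormander, used for systems in [Cordaro-Hounie1990]. By (d), every $f\in C^\infty(M)$ satisfies, for some $k$,
$$\Big|\int fv\,d\bZ\Big|\leq k\sum_j\|L_jv\|_{C^k}\quad{\rm for\ all}\ v\in C_c^\infty(B_{1/k}).$$
For fixed $k$ these $f$ form a closed convex symmetric set. By Baire's theorem there are $k,l,C$ such that $|\int fv\,d\bZ|\leq C\|f\|_{C^l}\sum_j\|L_jv\|_{C^k}$ for all $f,v\in C_c^\infty(B_{1/k})$.

\medbreak Suppose that $V\Subset B_{1/k}$ and that $h$ is a smooth solution near $\bar V$ with $\re h(p_0)=0$ for some $p_0\in V$ and $\re h\leq-2c$ on $\partial V$. Choose $\chi\in C_c^\infty(V)$ equal to $1$ where $\re h\geq-c$, and a test function $\beta$ with integral $1$. Put
$$v=\chi e^{\lambda h},\qquad f=\beta(\lambda(p-p_0))\,e^{-\lambda h}/\det Z_x.$$
For large $\lambda$ we have $\int fv\,d\bZ=\lambda^{-d}$, $\|f\|_{C^l}=O(\lambda^l)$ and $\|L_jv\|_{C^k}=O(\lambda^ke^{-c\lambda})$. This is a contradiction. Q.E.D.

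\vskip.3in\noindent{\bf\S 3.} {\sc Generation of Multipliers on Characteristic Set}

\bigbreak\noindent(3.1) {\it Semi-Positive Part of Characteristic Set.} For a real covector $\xi$ and a complex vector field $L$ put $\Levi_\xi(L)=\frac1i\xi([L,\bar L])$. If $Lh=0$, then $L\bar L(h+\bar h)=[L,\bar L]h$ and $\bar LL(h+\bar h)=-[L,\bar L]\bar h$. Therefore
$$(L\bar L+\bar LL)\,\re h=-\Levi_\xi(L)\quad{\rm with}\quad\xi=d\,\im h.\leqno{(3.1.1)}$$
For $(p,\theta)\in M\times(\C^m\setminus\{0\})$ let $\xi=\re(\theta\cdot dZ(p))$. Let $e(p,\theta)$ be the smallest eigenvalue of the Hermitian matrix $\frac1i\xi([L_j,\bar L_k])$. Define
$$\delta(p,\theta)=|\im(\theta\cdot dZ(p))|+\max(0,-e(p,\theta)),\qquad\Sigma^+=\{\delta=0\}.$$
The function $\delta$ is locally Lipschitz. The set $\Sigma^+$ parametrizes the nonzero characteristic covectors at which the Levi form is positive semi-definite. Our multipliers live on the target of the map
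$$\pi(p,\theta)=(Z(p),\theta)\in\C^{2m}.$$

\bigbreak\noindent(3.2) {\it Algorithm.} Fix $a_0\in\Sigma^+$ and a compact neighborhood $D$ of $a_0$ in $M\times(\C^m\setminus\{0\})$, and put $y_0=\pi(a_0)$. The {\it multipliers} at $a_0$ are the nonnegative functions on $\C^{2m}$ obtained in finitely many steps by the following procedures.

\medbreak\noindent(A) {\small\sc Initial Multiplier.} The function $g_0(z)=\min_{a\in D}\,(\delta(a)+|\pi(a)-z|)$ is a multiplier.

\medbreak\noindent(B) {\small\sc Derived Multiplier.} If $g$ is a multiplier, so is the function $g^\sharp$ defined as follows. The value $g^\sharp(y)$ is the supremum of $0$ and of all $r\in(0,1]$ for which there is a quadratic polynomial $q$ in $z-y$, with no constant term and with coefficients of modulus at most $1$, such that
$$\re q(z)\leq g(z)+g(y)-r|z-y|^2\quad{\rm for}\ |z-y|\leq r.\leqno{(3.2.1)}$$

\medbreak\noindent(C) {\small\sc Real Radical.} If $g_1,\cdots,g_l$ are multipliers, $f\geq0$, and $f^N\leq C(g_1+\cdots+g_l)$ near $y_0$ for some $N$ and $C$, then $f$ is a multiplier.

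\medbreak The system is of {\it finite ideal type} at $a_0$ if $a_0$ is an isolated point of $\Sigma^+\cap\pi^{-1}(y_0)$ and, for some $D$, the constant $1$ is a multiplier.

\medbreak At a zero of $g$, the number $g^\sharp$ measures how strongly the zero set of $g$ is peaked. Suppose that (3.2.1) holds with $C(g(z)+g(y))$ on the right and with coefficients bounded by $C\geq1$. Division by $C$ then gives $g^\sharp(y)\geq r/C$. From this one sees that finite ideal type is unaffected by affine changes of $Z$. It is also unaffected by changes of basis or coordinates, which alter $\delta$ by a bounded factor.

\bigbreak\noindent(3.3) {\it Kohn's Jacobian Procedure as a Special Case.} Let $f_1,\cdots,f_{2m}$ be smooth complex-valued functions such that each $|f_j|$ is a multiplier. Then $|\det(\partial f_j/\partial z_k)|$ is a multiplier.

\medbreak Indeed, $g=\sum|f_j|^2$ is a multiplier by (C). Near $y_0$ the smallest eigenvalue $\gamma(y)$ of its complex Hessian is at least $c|\det(\partial f_j/\partial z_k)|^2-C\sum|f_j|$. Taylor's formula at $y$ gives a quadratic polynomial $q$ with bounded coefficients, $q(y)=0$, and
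$$\re q(z)\leq g(z)-\gamma(y)|z-y|^2+C|z-y|^3.$$
Hence $g^\sharp\geq c\gamma$, and (C) applies.

\bigbreak\noindent(3.4) {\it Theorem (Hypoellipticity and Maximum Principle).} Suppose that a smooth locally integrable system is of finite ideal type at every point of $\Sigma^+$ over a neighborhood of $0$. Then it is hypoelliptic in some neighborhood of $0$ if and only if it has property (MP) in some neighborhood of $0$.

\bigbreak Now let $Z$ be real-analytic. Call a real-analytic submanifold $Y$ of $M\times\C^m$, of positive dimension, {\it pseudoconcave} if there is no quadratic polynomial $q$ on $\C^{2m}$ for which $\re q\circ\pi$ has a nondegenerate local maximum on $Y$. Arcs in a fiber of $\pi$ are pseudoconcave, and so are surfaces which $\pi$ maps diffeomorphically onto complex curves. In general, if $\pi$ embeds $Y$ as a CR submanifold, the condition says that $\pi(Y)$ has nonzero complex tangent spaces and that its Levi form is not definite in any conormal direction.

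\bigbreak\noindent(3.5) {\it Theorem (Geometric Condition for Termination).} A real-analytic system is of finite ideal type at every point of $\Sigma^+$ if and only if $\Sigma^+$ contains no pseudoconcave submanifold. In that case, by Theorems (2.1) and (3.4), hypoellipticity near $0$, solvability of (1.2.1) at $0$, and property (MP) near $0$ are all equivalent.

\vskip.3in\noindent{\bf\S 4.} {\sc Maximum Principle in Phase Space}

\bigbreak We use the FBI transform in the variables $x$. The weight in (4.1) and the signature count in (4.4) are taken from the calculus of [Sj\"ostrand1982]. Throughout, (1.1.1) is in force, and $u$ is a distribution near $0$ with all $L_ju$ smooth.

\bigbreak\noindent(4.1) {\it Weight.} Choose $r_0$ so small that the Hessian of $x\mapsto\frac12\re(\zeta-Z(x,t))^2$ is at least $\frac12I$ for $|x|,|t|,|\zeta|\leq r_0$, where $\zeta\in\C^m$. If $r_1<\min(r_0,1)$ is small enough and $|t|,|\zeta|<r_1$, this function has its minimum at a point $x(t,\zeta)$ which depends smoothly on $(t,\zeta)$ and satisfies $|x(t,\zeta)|\leq r_0/4$. Denote the minimum by $-\Phi(t,\zeta)$. Then
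$$-\tfrac12\re(\zeta-Z(x,t))^2\leq\Phi(t,\zeta)-\tfrac14|x-x(t,\zeta)|^2\quad{\rm for}\ |x|\leq r_0.\leqno{(4.1.1)}$$
To $a=(t,\zeta)$ we attach $p=(x(t,\zeta),t)$ and $\theta=i(\zeta-Z(p))$, so that $\zeta=Z(p)-i\theta$. The equation for the minimum says that $\theta\cdot Z_x(p)$ is real. Differentiation gives
$$\Phi=\tfrac12\re\theta^2,\qquad2\partial_\zeta\Phi=i\theta,\qquad d_t\Phi=\im(\theta\cdot dZ(p)).\leqno{(4.1.2)}$$
Let $X$ be the set of $(t,\zeta)$ with $|t|,|\zeta|<r_1$ and $\theta\neq0$. Through the injective map $a\mapsto(p,\theta)$ we regard $\delta$ and $\pi$ as functions on $X$, and we write $\Sigma^+$ also for the zero set of $\delta$ in $X$. Put $\kappa=r_1/2$ and
$$X_0=\{(0,-i\theta):\theta\in\R^m,\ |\theta|=\kappa\}.$$
This is a compact subset of $X$, and its points correspond to $p=0$.

\bigbreak\noindent(4.2) {\it Transform.} The wave front set of $u$ contains no conormal to the slices $t={\rm const}$. So $u$ is a smooth function of $t$ with values in distributions in $x$, locally of bounded order. Take $r_0$ small enough, and let $\chi\in C_c^\infty(\{|x|<r_0\})$ equal $1$ for $|x|\leq r_0/2$. For $\lambda\geq1$ put
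$$F(t,\zeta)=\int e^{-\lambda(\zeta-Z(x,t))^2/2}\chi(x)u(x,t)\det Z_x\,dx,\qquad G=|F|e^{-\lambda\Phi}.$$
The function $F$ is holomorphic in $\zeta$. Uniformly on compact subsets of $X$ the following hold.

\medbreak\noindent(4.2.1) $F$ and $\partial_\zeta F$ are $O(\lambda^{k_0})e^{\lambda\Phi}$ for some $k_0$.

\medbreak\noindent(4.2.2) $\partial_tF$, $\partial_t^2F$ and $\partial_t\partial_\zeta F$ are $O(\lambda^{-\infty})e^{\lambda\Phi}$.

\medbreak The first statement follows from (4.1.1). For the second, $\partial_{t_j}F$ is the transform of $L_j(\chi u)=\chi L_ju+(L_j\chi)u$. The contribution of the second term is exponentially small by (4.1.1). The first term is smooth, and the gradient of the phase at $x(t,\zeta)$ is $-\theta\cdot Z_x\neq0$. Its contribution is therefore negligible by nonstationary phase [H\"ormander1983, Theorem 7.7.1]. The second derivatives are treated in the same way.

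\bigbreak\noindent(4.3) {\it Lemma (Recovery of Smoothness).} If $G$ is uniformly negligible on a neighborhood of $X_0$, then $u$ is smooth near $0$.

\medbreak\noindent{\it Proof.} For $(x,t)$ near $0$ and $\xi\in\R^m$ with $|\xi|\geq1$, put $\lambda=|\xi|/\kappa$. Define $\theta$ by $\lambda\,\theta\cdot Z_x(x,t)=\xi$, and put $\zeta=Z(x,t)-i\theta$. Then $(t,\zeta)$ is near $X_0$ and $x(t,\zeta)=x$. Write $Z=Z(x,t)$ and $Z'=Z(x',t)$. We have
$$I(x,t,\xi):=e^{-\lambda\theta^2/2}F(t,\zeta)=\int e^{i\xi\cdot(x-x')}e^{\lambda Q}\chi(x')u(x',t)\det Z_x(x',t)\,dx',$$
where
$$Q=i\theta\cdot\big(Z-Z'-Z_x(x,t)(x-x')\big)-\tfrac12(Z-Z')^2.$$
The function $\lambda Q$ is homogeneous of degree $1$ in $\xi$ and vanishes to second order at $x'=x$. Moreover $\re Q\leq-\frac14|x-x'|^2$ by (4.1.1). Hence $e^{\lambda Q}$ is an amplitude of class $S^0_{1,1/2}$, uniformly in $t$, and it equals $1$ at $x'=x$. After a cutoff at small $\xi$, the integral $\int I\,d\xi$ is thus the result of applying to $u(\cdot,t)$ a pseudodifferential operator of type $(1,\frac12)$ which is elliptic near $x=0$.

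\medbreak By (4.1.2) we have $|I|=G$, which decreases rapidly in $\xi$. Each $x$-derivative of $I$ grows at most polynomially, so by interpolation it also decreases rapidly. By elliptic regularity all $x$-derivatives of $u$ are bounded near $0$, uniformly in $t$. The equations then bound all other derivatives. Q.E.D.

\bigbreak\noindent(4.4) {\it Lemma (Transfer of Maximum Principle).} Suppose that (MP) holds in a neighborhood of $\{|x|,|t|\leq r_0\}$. If $v(\zeta)$ is smooth and strictly plurisubharmonic, then $v(\zeta)-\Phi(t,\zeta)$ obeys the maximum principle in $X$.

\medbreak\noindent{\it Proof.} Suppose that $v-\Phi\leq0$ on $\bar V$, with equality at $(t_1,\zeta_1)\in V$ and nowhere on $\partial V$. The set $T$ of all $t$ with $(t,\zeta_1)\in V$ and $\Phi(t,\zeta_1)=v(\zeta_1)$ is compact. Choose a quadratic polynomial $h$ with $\re h(\zeta_1)=v(\zeta_1)$ and $v\geq\re h+c|\zeta-\zeta_1|^2$ near $\zeta_1$. After a small change of its second-order part, we may assume that $h''+I$ is invertible. Near $T\times\{\zeta_1\}$ the function $W=\re h-\Phi$ satisfies $W\leq-c|\zeta-\zeta_1|^2$, and it vanishes exactly on $T\times\{\zeta_1\}$.

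\medbreak Let $q(z)$ be the critical value of $\zeta\mapsto h(\zeta)+\frac12(\zeta-z)^2$. It is a quadratic polynomial. Put
$$S(x,t,\zeta)=h(\zeta)+\tfrac12(\zeta-Z(x,t))^2,\leqno{(4.4.1)}$$
so that $W=\min_x\re S$. Fix $t_2\in T$ and put $x_2=x(t_2,\zeta_1)$. The function $\re S(\cdot,t_2,\cdot)$ is critical at $(x_2,\zeta_1)$. We count the signs of its Hessian in two ways. The $x$-block is positive definite. Its Schur complement is the $\zeta$-Hessian of $W$, which is negative definite. So the Hessian has $m$ positive and $2m$ negative eigenvalues. The $\zeta$-block is the real part of a nondegenerate complex quadratic form, and has $m$ eigenvalues of each sign. Its Schur complement is therefore negative definite. This complement is the $x$-Hessian of $\re q(Z(x,t_2))$ at $x_2$.

\medbreak For $t$ near $t_2$ let $(x_t,\zeta_t)$ be the nearby critical point of $\re S(\cdot,t,\cdot)$. Then $x_t=x(t,\zeta_t)$, and $x_t$ is the critical point of the strictly concave function $\re q(Z(\cdot,t))$. Hence, for $(x,t)$ near $(x_2,t_2)$,
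$$\re q(Z(x,t))\leq\re S(x_t,t,\zeta_t)=W(t,\zeta_t)\leq0.$$
Equality holds throughout exactly when $t\in T$ and $x=x(t,\zeta_1)$. So $\re q(Z)$ vanishes on the compact set $\{(x(t,\zeta_1),t):t\in T\}$ and is negative on the rest of a neighborhood of it. This contradicts (MP). Q.E.D.

\bigbreak Where $F\neq0$ put
$$\Theta=\frac{\partial_\zeta F}{\lambda F},\qquad\hat\pi=(\zeta+\Theta,\,-i\Theta)\in\C^{2m}.$$
Unlike $\pi$, the map $\hat\pi$ is holomorphic in $\zeta$. The next lemma shows that the two maps almost agree where $G$ is close to its maximum.

\bigbreak\noindent(4.5) {\it Lemma (Points of Near Maximum).} Fix $N$, $k$ and a compact subset of $X$. Let $a$ belong to it, and let $\mu\geq\lambda^{-N}$. Suppose that $G(a)\geq e^{-k}\mu$ and that $G\leq\mu$ on the ball of radius $\lambda^{-1/4}$ about $a$. Then, for large $\lambda$,
$$|\hat\pi(a)-\pi(a)|\leq C\lambda^{-1/2},\qquad\delta(a)\leq C\lambda^{-1/4}.$$

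\medbreak\noindent{\it Proof.} Let $a=(t,\zeta)$. For $|\zeta'-\zeta|\leq\lambda^{-1/2}$ the holomorphic function
$$F(t,\zeta')\exp\big(-\lambda\Phi(a)-2\lambda\,\partial_\zeta\Phi(a)\cdot(\zeta'-\zeta)\big)$$
is bounded by $C\mu$. Cauchy's estimate gives $|\Theta(a)-2\partial_\zeta\Phi(a)|\leq C\lambda^{-1/2}$. By (4.1.2) this is the first assertion.

\medbreak The function $\log G-(k+1)\lambda^{1/2}|\cdot-a|^2$ has its maximum on the ball at an interior point $a'=(t',\zeta')$, and $G(a')\geq G(a)$. Let $h=\lambda^{-1}\log F(t',\cdot)$ near $\zeta'$, and let $W=\re h-\Phi$. By (4.2.1) and (4.2.2), the first and second derivatives of $W$ and of $\lambda^{-1}\log G$ at $a'$ differ by negligible amounts. So at $a'$
$$|dW|\leq C\lambda^{-1/2},\qquad{\rm Hess}\,W\leq C\lambda^{-1/2}I.$$
In particular $|\im(\theta\cdot dZ)|=|d_t\Phi|\leq C\lambda^{-1/2}$ there.

\medbreak Define $S$ by (4.4.1) with this $h$. Let ${\mathcal N}$ be the graph $x=x(t,\zeta)$, which has the equations $\partial_x\re S=0$. We work at the point of ${\mathcal N}$ over $a'$. There $|d\,\re S|\leq C\lambda^{-1/2}$, and the Hessian of $\re S$ restricted to $T{\mathcal N}$ is that of $W$. Let $L=\sum c_jL_j$ with constant $c$ of length $1$. The matrix $\partial_{\bar\zeta}\partial_x\re S=-\frac12\overline{Z_x}$ is invertible. We can therefore choose a bounded constant vector $b$ for which $\tilde L=L+b\cdot\partial_{\bar\zeta}$ lies in $\C\otimes T{\mathcal N}$ at our point. It follows that
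$$(\tilde L\bar{\tilde L}+\bar{\tilde L}\tilde L)\,\re S\leq C\lambda^{-1/2}.$$
Now $\tilde LS=0$, $[\tilde L,\bar{\tilde L}]=[L,\bar L]$ and $d_{x,t}S=i\theta\cdot dZ$. By (3.1.1) the left side equals $-\Levi_\xi(L)$ with $\xi=\re(\theta\cdot dZ)$. Thus $\delta(a')\leq C\lambda^{-1/2}$. Since $\delta$ is Lipschitz, $\delta(a)\leq C\lambda^{-1/4}$. Q.E.D.

\bigbreak\noindent(4.6) {\it Corollary.} $G$ is uniformly negligible on every compact set $K\subset X\setminus\Sigma^+$.

\medbreak\noindent{\it Proof.} Otherwise, for some $N$ and some arbitrarily large $\lambda$, there is a point of $K$ where $G\geq\lambda^{-N}$. Starting from it, move as long as possible to a point within distance $\lambda^{-1/4}$ at which $G$ is at least twice as large. By (4.2.1) this stops after $O(\log\lambda)$ steps, at a point $a$ whose distance from $K$ tends to $0$. Lemma (4.5) with $\mu=2G(a)$ gives $\delta(a)\to0$, a contradiction. Q.E.D.

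\vskip.3in\noindent{\bf\S 5.} {\sc Hypoellipticity from Termination of Algorithm}

\bigbreak We now prove Theorem (3.4).

\bigbreak\noindent(5.1) {\it Necessity of (MP).} If (MP) fails in $U$, take $V'$, $p_1$ and $q$ from Lemma (1.4). The function $u=(-q(Z))^{1/3}$ is a continuous solution on $V'$, being the uniform limit of the smooth solutions $(\varepsilon-q(Z))^{1/3}$. It vanishes at $p_1$ and satisfies $|u|\geq c|Z-Z(p_1)|^{2/3}$. So it is not smooth, and the system is not hypoelliptic in $U$.

\bigbreak\noindent(5.2) {\it Contact Sets.} Now assume (MP) and finite ideal type in a neighborhood of $0$. Since the coordinates (1.1.1) can be centered at any point, it suffices to show that $u$ is smooth near $0$. By (4.3) and (4.6) it suffices to show that $G$ is negligible near each $a_0=(0,\zeta_0)\in X_0\cap\Sigma^+$. Put $y_0=\pi(a_0)$, and fix a set $D$ and a derivation of the multiplier $1$ as in (3.2).

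\medbreak Choose $r_2$ so small that
$$D_0=\{|t|\leq r_2,\ |\zeta-\zeta_0|\leq r_2\}\subset X$$
corresponds to a subset of $D$, and that $a_0$ is the only point of $\Sigma^+\cap D_0$ over $y_0$. Let $D_1$ be the open concentric set with radii $r_2/2$. Choose $R_0$ so small that the compact set
$$\{a\in D_0\setminus D_1:|\pi(a)-y_0|\leq2R_0\}\leqno{(5.2.1)}$$
does not meet $\Sigma^+$. We also require that the finitely many inequalities used in procedure (C) during the derivation hold for $|z-y_0|\leq2R_0$. By (4.6), $G$ is negligible on (5.2.1).

\medbreak Suppose that $G$ is not negligible on $\{a\in D_0:|\pi(a)-y_0|\leq R_0\}$. Put $\ell=(\log\lambda)^{-2}$. We repeat the doubling argument of (4.6), now allowing any step within $D_0$ which moves $\pi$ by at most $\ell$. It gives a number $N$ and, along a sequence $\lambda\to\infty$, points $a_\lambda\in D_0$ with $|\pi(a_\lambda)-y_0|\leq R_0+o(1)$ such that
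$$\mu:=2G(a_\lambda)\geq\lambda^{-N},\qquad G\leq\mu\ \ {\rm on}\ \{a\in D_0:|\pi(a)-\pi(a_\lambda)|\leq\ell\}.$$
From now on $\lambda$ runs through this sequence. For $k\geq1$ and $0<\sigma<1$ define the {\it contact sets}
$$E_{k,\sigma}=\{a\in D_0:|\pi(a)-\pi(a_\lambda)|\leq\sigma\ell,\ G(a)\geq e^{-k}\mu\}.$$
They contain $a_\lambda$. For fixed $k,\sigma$ and large $\lambda$ they lie in $D_1$, and Lemma (4.5) applies at each of their points.

\medbreak Call a function $g\geq0$ on $\C^{2m}$ {\it small} if there is $\varepsilon>0$ with the following property: for every $k$ and $\sigma$, we have $g\circ\pi\leq\lambda^{-\varepsilon}$ on $E_{k,\sigma}$ for all large $\lambda$. The initial multiplier is small by Lemma (4.5). Procedure (C) clearly preserves smallness. The next lemma shows that procedure (B) does too. So the constant $1$ is small, which is absurd because the contact sets are not empty. This contradiction proves Theorem (3.4).

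\bigbreak\noindent(5.3) {\it Lemma.} If $g$ is small with exponent $\varepsilon\leq\frac14$, then $g^\sharp$ is small with exponent $\varepsilon/4$.

\medbreak\noindent{\it Proof.} Put $r=\lambda^{-\varepsilon/4}$. Suppose that for some $k,\sigma$ and arbitrarily large $\lambda$ there is $a\in E_{k,\sigma}$ such that $g^\sharp(y)>r$ at $y=\pi(a)$. Take $q$ as in (3.2.1) for this $r$ and $y$.

\medbreak\noindent{\it Step One. Choice of a Maximum Point.} Fix $\sigma'\in(\sigma,1)$. For large $\lambda$ the compact set
$$A=\{a'\in D_0:|\pi(a')-y|\leq r,\ G(a')\geq e^{-k-7}\mu\}$$
is contained in $E_{k+7,\sigma'}$. On $A$ we therefore have $G\leq\mu$, $g\circ\pi\leq\lambda^{-\varepsilon}$ and $|\hat\pi-\pi|\leq C\lambda^{-1/2}$. By (3.2.1),
$$\lambda^\varepsilon\re q(\hat\pi)\leq3-\lambda^{3\varepsilon/4}|\pi-y|^2\ \ {\rm on}\ A,\qquad\lambda^\varepsilon\re q(\hat\pi(a))\geq-1.$$
Let $a^*=(t^*,\zeta^*)$ be a maximum point on $A$ of
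$$\Psi=\log(G/\mu)+\lambda^\varepsilon\re q(\hat\pi)+|\zeta|^2.$$
Since $\Psi(a^*)\geq\Psi(a)\geq-k-1$ and $|\zeta|\leq1$, we obtain
$$G(a^*)\geq e^{-k-5}\mu,\qquad|\pi(a^*)-y|\leq C\lambda^{-3\varepsilon/8}=o(r).\leqno{(5.3.1)}$$

\medbreak\noindent{\it Step Two. Replacement of $F$ by a Function of $\zeta$ Alone.} Put $H(\zeta)=F(t^*,\zeta)$ and $B=\{|\zeta-\zeta^*|<\lambda^{-2}\}$. Let $\omega$ be the component containing $t^*$ of
$$\{t:|t|<r_2,\ \Phi(t,\zeta^*)<\Phi(a^*)+\lambda^{-1}\}.$$
For $|\zeta-\zeta^*|\leq\lambda^{-1}$ we have $|H(\zeta)|\leq C|H(\zeta^*)|$. By Cauchy's estimates, on $\bar B$,
$$H(\zeta)=H(\zeta^*)(1+O(\lambda^{-1})),\qquad\hat\pi(t^*,\zeta)=\hat\pi(a^*)+O(\lambda^{-1}).$$
Join $t^*$ to any $t\in\bar\omega$ by a polygon as in (1.5) with $\rho=\lambda^{-1}$. Its length is $O(\lambda^{n-1})$, and along it $\Phi(\cdot,\zeta)\leq\Phi(a^*)+C\lambda^{-1}$ for $\zeta\in\bar B$. Also $|H(\zeta^*)|\geq c\lambda^{-N}e^{\lambda\Phi(a^*)}$. Integrating (4.2.2) along the polygon, for $F$ and for $\partial_\zeta F$, we find on $\bar\omega\times\bar B$
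$$F(t,\zeta)=H(\zeta)(1+O(\lambda^{-\infty})),\qquad\hat\pi(t,\zeta)=\hat\pi(t^*,\zeta)+O(\lambda^{-\infty}).\leqno{(5.3.2)}$$
In particular $G\geq e^{-2}G(a^*)\geq e^{-k-7}\mu$ on this set.

\medbreak We claim that $\bar\omega\times\bar B\subset A$. The intersection of the two sets is closed and contains $a^*$. Each of its points lies in $D_1$ and satisfies
$$|\pi-y|\leq|\hat\pi-\hat\pi(a^*)|+|\pi(a^*)-y|+C\lambda^{-1/2}=o(r).$$
So the intersection is also open in the connected set $\bar\omega\times\bar B$, and the claim follows. Consequently $\bar\omega$ does not reach $|t|=r_2$, and
$$\Phi(t,\zeta^*)=\Phi(a^*)+\lambda^{-1}\quad{\rm for}\ t\in\partial\omega.\leqno{(5.3.3)}$$

\medbreak\noindent{\it Step Three. Violation of the Maximum Principle.} The map $\zeta\mapsto\hat\pi(t^*,\zeta)$ is holomorphic and $H$ has no zeros on $\bar B$. Therefore
$$v(\zeta)=\log|H(\zeta)/\mu|+\lambda^\varepsilon\re q(\hat\pi(t^*,\zeta))+|\zeta|^2-\tfrac12|\zeta-\zeta^*|^2$$
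is strictly plurisubharmonic near $\bar B$. By (5.3.2), on $\bar\omega\times\bar B$,
$$v-\lambda\Phi=\Psi-\tfrac12|\zeta-\zeta^*|^2+O(\lambda^{-\infty}),$$
and there is no error term when $t=t^*$. At $a^*$ the value of $v-\lambda\Phi$ is $\Psi(a^*)$. On $\bar\omega\times\partial B$ it is at most $\Psi(a^*)-\frac12\lambda^{-4}+O(\lambda^{-\infty})$. On $\partial\omega\times\bar B$, by (5.3.3), it equals
$$v(\zeta)-\lambda\Phi(t^*,\zeta)-1+O(\lambda^{-1})\leq\Psi(a^*)-\tfrac12.$$
For large $\lambda$ the function $v/\lambda-\Phi$ thus violates the maximum principle on $\omega\times B$. This contradicts Lemma (4.4). Q.E.D.

\vskip.3in\noindent{\bf\S 6.} {\sc Geometric Condition for Termination in Real-Analytic Case}

\bigbreak We prove Theorem (3.5). The descent through sets of decreasing dimension follows the pattern of [Kohn1979, \S6]. Its use together with peak functions is modeled on [Diederich-Fornaess1979] and [Sibony1987].

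\bigbreak\noindent(6.1) {\it Facts about Subanalytic Sets.} We call a set or function {\it definable} if it is globally subanalytic. We use the following standard facts [van den Dries-Miller1996].
\begin{itemize}
\item[(i)] Definability is preserved by first-order definitions, and definable maps have definable sections over their images.
\item[(ii)] Let $K$ be compact and definable, and let finitely many definable maps on $K$ be given. There is a compact definable $K'\subset K$ of smaller dimension such that $K\setminus K'$ is a real-analytic manifold of dimension $\dim K$ on which the maps are real-analytic.
\item[(iii)] A nowhere dense definable subset of a definable manifold has a closure of smaller dimension. An infinite definable set contains a real-analytic arc.
\item[(iv)] (\L ojasiewicz inequality.) If $K'\subset K$ are compact and definable, a positive continuous definable function on $K\setminus K'$ is bounded below by $c\,\dist(\cdot,K')^N$ for some $c$ and $N$.
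\end{itemize}
We put $\dist(\cdot,\emptyset)=1$.

\bigbreak\noindent(6.2) {\it Termination in the Absence of Pseudoconcave Submanifolds.} Suppose that $\Sigma^+$ contains no pseudoconcave submanifold. Let $a_0\in\Sigma^+$, and let $D$ be a small closed ball about it. The fibers of $\pi$ in $\Sigma^+\cap D$ contain no arcs, so they are finite. The initial multiplier $g_0$ is continuous and definable, and its zero set is $K_0=\pi(\Sigma^+\cap D)$. By (iv) and (C), $\dist(\cdot,K_0)$ is a multiplier. It is now enough to prove the following statement, since after at most $4m+1$ applications it yields the multiplier $\dist(\cdot,\emptyset)=1$.

\medbreak\noindent(6.2.1) If $K\subset K_0$ is compact, definable and nonempty, and $g=\dist(\cdot,K)$ is a multiplier, then $\dist(\cdot,K')$ is a multiplier for some compact definable $K'\subset K$ with $\dim K'<\dim K$.

\medbreak The function $g^\sharp$ is definable. Choose $K'$ by (i) and (ii) so that, on the manifold $K\setminus K'$, the function $g^\sharp$ is continuous and $\pi$ has a real-analytic section with values in $\Sigma^+\cap D$. The image under this section of a nonempty open subset of $K\setminus K'$ is a submanifold contained in $\Sigma^+$, so it is not pseudoconcave. Hence at a dense set of points $y\in K\setminus K'$ there is a quadratic polynomial $q$ with $q(y)=0$ and $\re q(z)\leq-c|z-y|^2$ for $z\in K$ near $y$. If $\dim K=0$, this holds with $q=0$. Comparing any $z$ near $y$ with a nearest point of $K$, we get
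$$\re q(z)\leq Cg(z)-\tfrac c2|z-y|^2.$$
So $g^\sharp(y)>0$. By (iii) we can enlarge $K'$, keeping its dimension below $\dim K$, so that $g^\sharp>0$ on $K\setminus K'$. Then (iv) gives $g^\sharp\geq c\,\dist(\cdot,K')^N$ on $K$, with $N\geq1$.

\medbreak Now let $y$ be any point near $y_0$ and let $y_1\in K$ be nearest to $y$. Let $0<r<g^\sharp(y_1)$, and let $q$ satisfy (3.2.1) at $y_1$. If $g(y)=|y-y_1|\leq r/2$, then
$$\re(q(z)-q(y))\leq g(z)+Cg(y)-\tfrac r2|z-y|^2\quad{\rm for}\ |z-y|\leq r/2,$$
so that $g^\sharp(y)\geq cr$. In either case, then, $g(y)+g^\sharp(y)\geq c\,g^\sharp(y_1)$. Since $\dist(y,K')\leq g(y)+\dist(y_1,K')$, we conclude that
$$\dist(\cdot,K')^N\leq C(g+g^\sharp)\quad{\rm near}\ y_0.$$
Procedures (B) and (C) give (6.2.1).

\bigbreak\noindent(6.3) {\it Pseudoconcave Submanifolds Prevent Termination.} Let $Y\subset\Sigma^+$ be pseudoconcave. Passing to an open subset, we may assume that $\pi|_Y$ has constant rank. If the rank is less than $\dim Y$, the points of $Y$ are not isolated in their fibers. Otherwise we may assume that $\pi$ embeds $Y$. Take $a_0\in Y$. The initial multiplier vanishes on $\pi(Y)$ near $y_0$, and procedure (C) preserves this property. Procedure (B) preserves it too. For if $g$ vanishes on $\pi(Y)$ near $y\in\pi(Y)$ and $g^\sharp(y)>0$, then (3.2.1) gives a nondegenerate maximum of $\re q\circ\pi$ on $Y$. So $1$ is not a multiplier. This completes the proof of Theorem (3.5). Q.E.D.

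\vskip.3in\noindent{\bf\S 7.} {\sc Application to CR Manifolds and Examples}

\bigbreak\noindent(7.1) {\it Corollary (Poincar\'e Lemma in Top Degree).} Let $M$ be a smooth generic submanifold of $\C^m$ of positive CR dimension and of any codimension. The equation for $\bar\partial_b$ in top degree is locally solvable at $0$ if and only if there is a neighborhood of $0$ over which no characteristic covector has a definite Levi form.

\medbreak\noindent{\it Proof.} Here $Z$ is the inclusion. If (MP) fails, Lemma (1.4) gives $q$ such that $\re q$ has a nondegenerate maximum on $M$. By (3.1.1) the Levi form of the characteristic covector $d\,\im q$ is positive definite there. Conversely, a definite Levi form gives a strictly plurisubharmonic function vanishing on $M$ near the point. The real part of its Levi polynomial has a strict local maximum on $M$, so (MP) fails. Now apply Theorem (2.1). Q.E.D.

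\bigbreak\noindent(7.2) {\it Kohn's Ideals without Pseudoconvexity.} Let $M=\{r=0\}$ be a smooth real hypersurface in $\C^m$, with $m=n+1$ and $dr\neq0$. Let $X_0,X_1,\cdots,X_n$ be a frame of type $(1,0)$ near $0$ with $X_0r=1$ and $X_jr=0$ for $j\geq1$. Let $\Lambda=(\partial\bar\partial r(X_j,\bar X_k))_{j,k\geq1}$ be the Levi matrix.

\medbreak Let $J_0$ consist of the smooth germs $f$ on $M$ at $0$ such that some power of $|f|$ is bounded by a constant times the distance from $\Lambda$ to the set of semi-definite matrices. Consider the $n\times n$ determinants each of whose rows is either $(\partial\bar\partial r(X_l,\bar X_j))_{1\leq l\leq n}$ for some $j\geq1$, or $(X_1f,\cdots,X_nf)$ for some $f\in J_\nu$. Let $J_{\nu+1}$ be the real radical of the ideal generated by these determinants and by $J_\nu$. For pseudoconvex $M$ we have $J_0=0$, and these are the ideals of [Kohn1979] for $(0,1)$-forms.

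\bigbreak\noindent(7.3) {\it Corollary.} Suppose that $1\in J_\nu$ for some $\nu$. Then $\bar\partial_b$ is hypoelliptic on functions near $0$ if and only if the Levi form is nowhere definite near $0$.

\medbreak\noindent{\it Proof.} The hypothesis persists at points near $0$, and $\pi$ is injective. By Theorem (3.4) and the proof of (7.1), it suffices to show that $|f|$ is a multiplier for every $f\in J_\nu$, extended smoothly as a function of $z\in\C^m$ alone.

\medbreak Use coordinates $(z,\theta)$ on $\C^{2m}$ and write $\theta(X)=\theta\cdot dz(X)$. The covector $\theta\cdot dz$ is real on $TM$ exactly when $\theta(X_j)=0$ for $j\geq1$ and $\re\theta(X_0)=0$. This means that $\theta\cdot dz=i\tau\,\partial r$ with $\tau$ real. By (A) and (C), the moduli of $r$, of $\theta(X_j)$ for $j\geq1$, of $\re\theta(X_0)$ and of the elements of $J_0$ are multipliers.

\medbreak Apply (3.3) to the $m$ functions $\theta(X_1),\cdots,\theta(X_n),\re\theta(X_0)$, to $r$, and to $n$ further functions. Each of the last $n$ is chosen to be some $\overline{\theta(X_j)}$ with $j\geq1$, or an element of $J_\nu$. The first $m$ functions have an invertible matrix of holomorphic $\theta$-derivatives, and the holomorphic $\theta$-derivatives of the others vanish. Where $\theta\cdot dz=i\tau\,\partial r$ we have
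$$X_l\overline{\theta(X_j)}=i\tau\,\partial\bar\partial r(X_l,\bar X_j),\qquad\tau\neq0.$$
So on the characteristic set the Jacobian is a nonvanishing multiple of the corresponding determinant in (7.2). Procedure (C) completes the induction on $\nu$. Q.E.D.

\medbreak For instance, let $M$ be given by $\im w=\varphi(z_1,z_2)$, with $\varphi$ smooth and $\det(\partial_j\bar\partial_k\varphi)\leq-c|z|^N$. Then $z_1,z_2\in J_0$ and $1\in J_1$. So $\bar\partial_b$ is hypoelliptic, with no further condition on the relative size of the two eigenvalues.

\bigbreak\noindent(7.4) {\it Complex Curves Are Not the Only Obstruction.} In the pseudoconvex theory the finite type condition is a condition on complex curves. The following example shows that in Theorem (3.4) finite D'Angelo type cannot replace finite ideal type. For $(z,w)\in\C^2\times\C^3$ put
$$Q(z)=\big(|z_1|^2-|z_2|^2,\ 2\,\re z_1\bar z_2,\ 2\,\im z_1\bar z_2\big),\qquad y=\im w-Q(z)\in\R^3.$$
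Let $M\subset\C^6$ be the hypersurface $\im w_0=|y|^2$. Its Levi form is the complex Hessian of $|y|^2$. On the two-dimensional space $\partial y_1=\partial y_2=\partial y_3=0$ it equals $-2\,y\cdot Q(dz)$, which has trace zero. So the Levi form is nowhere definite, and (MP) holds.

\medbreak On a holomorphic curve in $M$ through $0$, the harmonic function $\im w_0$ is nonnegative and vanishes at $0$. Hence $w_0$ and $y$ vanish identically. Taking the Laplacian of $y$ along the curve gives $Q(z')=0$. Since $|Q(z')|=|z'|^2$, the curve is constant. Thus the real-analytic hypersurface $M$ is of finite D'Angelo type at $0$.

\medbreak Nevertheless $\sqrt{w_0}$ is a continuous CR function on $M$ which is not smooth at $0$. The pseudoconcave submanifold of $\Sigma^+$ responsible for this is $\{w_0=0,\ y=0\}$, with the covector $dw_0$.

\bigbreak\noindent(7.5) {\it Remark on What Remains Open.} Theorem (2.1) needs no type condition, but Theorem (3.4) does, and finite ideal type is not necessary for hypoellipticity. For example, the system with $Z=x+it_1^3$ on $\R\times\R^2$ is hypoelliptic by [Maire1980], although the fibers of $\pi$ in $\Sigma^+$ are lines. We do not obtain a characterization of hypoellipticity in the presence of pseudoconcave submanifolds. We also do not treat systems which are not locally integrable, or the systems with several unknown functions which the setting of [Siu2017, \S5] allows.

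\bigbreak\noindent{\sc References}

\medbreak\noindent[Altomani-Hill-Nacinovich-Porten2010] A. Altomani, C. D. Hill, M. Nacinovich and E. Porten, Complex vector fields and hypoelliptic partial differential operators. {\it Ann. Inst. Fourier} \textbf{60} (2010), 987--1034.

\medbreak\noindent[Andreotti-Fredricks-Nacinovich1981] A. Andreotti, G. Fredricks and M. Nacinovich, On the absence of Poincar\'e lemma in tangential Cauchy-Riemann complexes. {\it Ann. Scuola Norm. Sup. Pisa} \textbf{8} (1981), 365--404.

\medbreak\noindent[Baouendi-Treves1981] M. S. Baouendi and F. Treves, A property of the functions and distributions annihilated by a locally integrable system of complex vector fields. {\it Ann. of Math.} \textbf{113} (1981), 387--421.

\medbreak\noindent[Berhanu-Cordaro-Hounie2008] S. Berhanu, P. D. Cordaro and J. Hounie, {\it An Introduction to Involutive Structures}. Cambridge University Press, 2008.

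\medbreak\noindent[Cordaro-Hounie1990] P. D. Cordaro and J. Hounie, On local solvability of underdetermined systems of vector fields. {\it Amer. J. Math.} \textbf{112} (1990), 243--270.

\medbreak\noindent[Cordaro-Hounie1999] P. D. Cordaro and J. Hounie, Local solvability for top degree forms in a class of systems of vector fields. {\it Amer. J. Math.} \textbf{121} (1999), 487--495.

\medbreak\noindent[Diederich-Fornaess1979] K. Diederich and J. E. Fornaess, Proper holomorphic maps onto pseudoconvex domains with real-analytic boundary. {\it Ann. of Math.} \textbf{110} (1979), 575--592.

\medbreak\noindent[van den Dries-Miller1996] L. van den Dries and C. Miller, Geometric categories and o-minimal structures. {\it Duke Math. J.} \textbf{84} (1996), 497--540.

\medbreak\noindent[Hill-Nacinovich2000] C. D. Hill and M. Nacinovich, A weak pseudoconcavity condition for abstract almost CR manifolds. {\it Invent. Math.} \textbf{142} (2000), 251--283.

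\medbreak\noindent[H\"ormander1967] L. H\"ormander, Hypoelliptic second order differential equations. {\it Acta Math.} \textbf{119} (1967), 147--171.

\medbreak\noindent[H\"ormander1983] L. H\"ormander, {\it The Analysis of Linear Partial Differential Operators I}. Springer, 1983.

\medbreak\noindent[Journ\'e-Tr\'epreau2006] J.-L. Journ\'e and J.-M. Tr\'epreau, Hypoellipticit\'e sans sous-ellipticit\'e: le cas des syst\`emes de $n$ champs de vecteurs complexes en $(n+1)$ variables. {\it S\'eminaire \'Equations aux D\'eriv\'ees Partielles}, \'Ecole Polytechnique, 2005--2006.

\medbreak\noindent[Kohn1979] J. J. Kohn, Subellipticity of the $\bar\partial$-Neumann problem on pseudo-convex domains: sufficient conditions. {\it Acta Math.} \textbf{142} (1979), 79--122.

\medbreak\noindent[Kohn2005] J. J. Kohn, Hypoellipticity and loss of derivatives. {\it Ann. of Math.} \textbf{162} (2005), 943--986.

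\medbreak\noindent[Maire1980] H.-M. Maire, Hypoelliptic overdetermined systems of partial differential equations. {\it Comm. Partial Differential Equations} \textbf{5} (1980), 331--380.

\medbreak\noindent[Meise-Vogt1997] R. Meise and D. Vogt, {\it Introduction to Functional Analysis}. Oxford University Press, 1997.

\medbreak\noindent[Mohsen2026] O. Mohsen, Microlocal maximal hypoellipticity from the geometric viewpoint: I. arXiv:2601.22122.

\medbreak\noindent[Nirenberg-Treves1963] L. Nirenberg and F. Treves, Solvability of a first order linear partial differential equation. {\it Comm. Pure Appl. Math.} \textbf{16} (1963), 331--351.

\medbreak\noindent[Sibony1987] N. Sibony, Une classe de domaines pseudoconvexes. {\it Duke Math. J.} \textbf{55} (1987), 299--319.

\medbreak\noindent[Siu2017] Y.-T. Siu, New procedure to generate multipliers in complex Neumann problem and effective Kohn algorithm. arXiv:1703.06257.

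\medbreak\noindent[Sj\"ostrand1982] J. Sj\"ostrand, Singularit\'es analytiques microlocales. {\it Ast\'erisque} \textbf{95} (1982).

\medbreak\noindent[Treves1971] F. Treves, Hypoelliptic partial differential equations of principal type. Sufficient conditions and necessary conditions. {\it Comm. Pure Appl. Math.} \textbf{24} (1971), 631--670.

\end{document}
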